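\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{center}
{\bf\large On the sign of the total curvature of open manifolds\\ with positive curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} The total curvature of an even-dimensional Riemannian manifold is the integral of its Gauss--Bonnet--Chern form. On a complete open manifold with sectional curvature $\geq0$, it is nonnegative in dimensions $2$ and $4$. We show that this open counterpart of Hopf's sign conjecture fails in every sufficiently large even dimension $n$. There are complete metrics on $\R^n$ with positive sectional curvature and negative total curvature, and they can be taken arbitrarily bi-Lipschitz close to the Euclidean metric.

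\setcounter{section}{-1}
\section{Introduction}

Let $\Omega$ denote the Gauss--Bonnet--Chern form of an even-dimensional Riemannian manifold $M$, normalized so that $\int_M\Omega=\chi(M)$ when $M$ is closed. Whenever $\Omega$ is integrable, $\int_M\Omega$ is called the {\it total curvature} of $M$. The classical result for open manifolds is due to Cohn-Vossen in dimension $2$ and to Poor in dimension $4$ (see also [Wa], [GW]).

\begin{theorem}[{[CV], [Po]}]\label{cv}
Let $M$ be a complete, orientable, open Riemannian manifold of dimension $2$ or $4$ with $\sec\geq0$. Then $\Omega$ is integrable, and
$$0\leq\int_M\Omega\leq\chi(M).$$
\end{theorem}

Extending Theorem \ref{cv} to higher dimensions is an old problem (cf. [Po], [Wa], [Y]). Our subject is its left half, which for closed manifolds is Hopf's sign conjecture.

\begin{question}\label{q}
Let $M$ be a complete open manifold of even dimension with $\sec\geq0$ and with $\Omega$ integrable. Is $\int_M\Omega\geq0$?
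\end{question}

The answer is affirmative in the cases where $\Omega\geq0$ is known pointwise. These include dimension $4$ (an observation of Milnor, see [Ch]), positively curved submanifolds of codimension two in Euclidean space ([We]), and manifolds with nonnegative curvature operator (cf. [BK]). In general the pointwise inequality is false, by the following theorem of Geroch.

\begin{theorem}[{[Ge], see also [Kl]}]\label{geroch}
There is an algebraic curvature tensor on $\R^6$ with positive sectional curvature and negative Gauss--Bonnet--Chern integrand.
\end{theorem}

\noindent A verification is included in the Appendix. Theorem \ref{geroch} by itself does not answer Question \ref{q}. One can insert Geroch's tensor into a positively curved metric near a point, but a compactly supported change of the metric leaves the total curvature unchanged. The negative part of the integrand must therefore be made to dominate at infinity. We show that this can be done in high dimensions. Let $g_E$ be the Euclidean metric on $\R^n$.

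\vskip2mm
\noindent{\bf Theorem A} {\it There is an integer $n_0$ with the following property. For every even $n\geq n_0$ and every $L>1$, there is a smooth metric $g$ on $\R^n$ with $\sec\geq0$ and $L^{-1}g_E\leq g\leq Lg_E$ such that $\Omega$ has compact support and}
$$\int_{\R^n}\Omega<0.$$

These metrics have many flat planes, but the flat planes can be removed.

\vskip2mm
\noindent{\bf Theorem B} {\it For every even $n\geq n_0$ and every $L>1$, there is a smooth metric $g$ on $\R^n$ with $\sec>0$ and $L^{-1}g_E\leq g\leq Lg_E$ such that $\Omega$ is integrable and $\int_{\R^n}\Omega<0$.}
\vskip2mm

All these metrics are complete. Since $L$ is arbitrary, Question \ref{q} has a negative answer even when the asymptotic volume ratio is required to be close to $1$. We do not compute $n_0$, and the question remains open for $6\leq n<n_0$. The theorems do not decide Hopf's conjecture for closed manifolds.

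Here is the idea. Geroch's tensor gives a nonnegatively curved metric on $\R^7$ with a conical end whose cross section carries a natural measure of both signs. A product of $N$ such odd-dimensional spaces has $\Omega=0$. On the graph of a small convex function over the product, the total curvature is to leading order the integral of a positive weight against the product measure. Convexity allows the weight to oscillate only slightly. As usual with tensor powers, however, the total variation of the product measure is exponentially larger than its total mass, so a slight oscillation determines the sign.

\vskip2mm

Our main tool is the Gauss equation for graphs, written with double forms ([Ku]). For a Euclidean space $V$ of dimension $n$, the space $\bigoplus_p\Lambda^pV^*\otimes\Lambda^pV^*$ is a commutative algebra, graded by $p$, under the product
$$(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta').$$
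We write $[\omega]$ for the coefficient of $\nu\otimes\nu$ in $\omega$, where $\nu$ is a unit $n$-form. A symmetric bilinear form $H$ has degree $1$, and
$$\tfrac12H^2(x,y;x,y)=H(x,x)H(y,y)-H(x,y)^2,\qquad [H^n/n!]=\det H.$$
A curvature tensor $R$ has degree $2$. Its sign is fixed by requiring that $R=g^2/2$ on the unit sphere. Then $[e^R]=0$ if $n$ is odd, and
$$\Omega=(2\pi)^{-n/2}[e^R]\,d\vol\quad\text{if $n$ is even.}$$

\begin{lemma}\label{graph}
Let $(P,g)$ have even dimension $n$ and curvature tensor $R$. For $u\in C^\infty(P)$ put $g_u=g+du\otimes du$, $H=\Hess u$ and $w=1+|du|^2$. Then
\begin{equation}\label{omega}
\Omega(g_u)=(2\pi)^{-n/2}\sum_{j\geq0}\frac{[e^RH^{2j}]}{2^j\,j!\,w^{j+1/2}}\,d\vol_g,
\end{equation}
where the brackets refer to $g$. If $\sec_g\geq0$ and $H\geq0$ (resp. $H>0$), then $g_u$ has $\sec\geq0$ (resp. $\sec>0$).
\end{lemma}

\begin{proof}
The metric $g_u$ is induced on the graph of $u$ in $P\times\R$, whose second fundamental form is $H/\sqrt w$. Its curvature tensor is thus $R+H^2/(2w)$. Passing from $g$ to $g_u$ multiplies the volume element by $\sqrt w$ and divides the bracket by $w$.
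\end{proof}

Theorems A and B are proved in Sections 1 and 2 respectively. The Appendix contains the proofs of Theorem \ref{geroch} and of Lemma \ref{blocks}, which supplies the factors of our products.

\section{Proof of Theorem A}

\subsection{Some preparations}

\begin{defn}
A {\it block} is a complete Riemannian manifold $W$ of odd dimension with $\sec\geq0$, together with a smooth proper function $r:W\to(0,\infty)$ that has a positive minimum, such that

\noindent(i) $\Hess r\geq0$ and $\Hess r+dr\otimes dr>0$;

\noindent(ii) $\{r\geq\frac1{10}\}$ is $[\frac1{10},\infty)\times Y$ with the metric $dr^2+r^2h$, where $(Y,h)$ is a closed Riemannian manifold.

\noindent We call $(Y,h)$ the {\it link} of $W$. It carries the signed measure
$$\mu=p\,d\vol_h,\qquad\text{where } p=[\exp(R_h-h^2/2)].$$
\end{defn}

Let $\dim W=2l+1$. On the conical part, the curvature tensor of $W$ is $R=r^2(R_h-h^2/2)$. Hence $\partial_r$ lies in the kernel of $R$, and
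\begin{equation}\label{cone}
R^l/l!=r^{-2l}p\;\nu^\perp\otimes\nu^\perp,\qquad d\vol=r^{2l}\,dr\,d\vol_h,
\end{equation}
where $\nu^\perp$ is a unit $2l$-form with kernel $\R\partial_r$.

\begin{lemma}\label{blocks}
For every small $\delta>0$ there are a $7$-dimensional block $W_\delta$, with link $(S^6,h_\delta)$ and measure $\mu_\delta$, and a block $W^d_\delta$ of each odd dimension $d\geq3$, with the following properties.

\noindent{\rm(i)} Each of these blocks is diffeomorphic to a Euclidean space by a map whose bi-Lipschitz constant tends to $1$ as $\delta\to0$.

\noindent{\rm(ii)} As $\delta\to0$, $h_\delta$ converges smoothly to the round metric, and $\delta^{-3}\mu_\delta$ converges smoothly to a measure $\mu_0$ whose density takes both signs.

\noindent{\rm(iii)} The measure on the link of $W^d_\delta$ has positive density.
\end{lemma}

We now fix some constants. By (ii), the total variation $T_0=|\mu_0|(S^6)$ is larger than $|\mu_0(S^6)|$. Choose $c\in(0,1)$ with $cT_0>|\mu_0(S^6)|$. Next choose a smooth $\varphi:S^6\to[-1,1]$ with $\int\varphi\,d\mu_0$ so close to $T_0$ that
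$$c\int\varphi\,d\mu_0>|\mu_0(S^6)|\quad\text{and}\quad\int\varphi\,d\mu_0>\sqrt c\,T_0.$$
Put
$$S=\mu_\delta(S^6),\qquad T=|\mu_\delta|(S^6),\qquad B=\int\varphi\,d\mu_\delta.$$
Then there is $\lambda\in(0,1)$ such that, for all sufficiently small $\delta$,
\begin{equation}\label{gap}
B>0,\qquad |S|\leq\lambda cB,\qquad \sqrt c\,T\leq\lambda B.
\end{equation}
Moreover, the $C^2$-norm of $\varphi$ with respect to $h_\delta$ is bounded independently of $\delta$. In this section the constant $C$, and the meaning of ``$N$ is large'', depend only on this bound, on $c$ and on $\lambda$. In particular, they do not depend on $\delta$.

\subsection{A convex function on a product of blocks}

Every large even $n$ can be written as $n=7(N-1)+d$, with $N$ even and $d\in\{7,9,\dots,19\}$. Let
$$(P,g)=W_1\times\dots\times W_N,\qquad W_1=\dots=W_{N-1}=W_\delta,\quad W_N=W^d_\delta.$$
We write $d_i=2l_i+1$, $R_i$, $r_i$, $Y_i$ and $\mu_i$ for the dimension, curvature tensor, function, link and measure of $W_i$. Put $\mathbf r=(r_1,\dots,r_N)$, with Euclidean norm $|\mathbf r|$, and
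$$\bar r=\frac1N\sum_ir_i,\qquad r_*=\max_ir_i,\qquad \hat r=\max\{1,r_*\}.$$

On the product of the conical parts, the field $E=\sum r_i\partial_{r_i}$ satisfies $\nabla_vE=v$ and lies in the kernel of $R=\sum R_i$. We call a function $F$ {\it homogeneous} on an open subset of this product if $EF=F$ there. In that case $\Hess F(E,\cdot)=0$. Contraction with $E$ in the first slot is an antiderivation, and it is injective in the top degree. Therefore
\begin{equation}\label{euler}
[R_1^{k_1}\cdots R_N^{k_N}\Hess F_1\cdots\Hess F_s]=0\quad\text{where $F_1,\dots,F_s$ are homogeneous.}
\end{equation}

Regard $\varphi$ as a function on the conical part of $W_\delta$, constant along rays, and extend it to a smooth function $W_\delta\to[-1,1]$. Define
$$\alpha=c^{N-1},\qquad\sigma=\alpha^{3/2},\qquad\Phi(x)=\prod_{i<N}\varphi(x_i),$$
$$a=1+\frac1{4N}-\alpha\Phi,\qquad U=a\,\bar r+\sigma|\mathbf r|.$$
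For large $N$ we have $1\leq a\leq1+\frac1{3N}$. We shall need $U$ only on the closed set
$$Z=\{x\in P\mid r_i\geq\hat r/4\text{ for all }i\},$$
which lies in the interior of the product of the conical parts.

\begin{lemma}\label{Uconvex}
If $N$ is large, then $\Hess U\geq0$ on $Z$.
\end{lemma}

\begin{proof}
Since $U$ is homogeneous, it is enough to consider vectors $v\perp E$. Write $v=v'+v''$, with $v'$ in the span of the $\partial_{r_i}$ and $v''$ tangent to the links. Then
$$\Hess\bar r(v,v)\geq\frac{|v''|^2}{Nr_*},\qquad \Hess|\mathbf r|(v,v)=\frac{|v|^2}{|\mathbf r|}\geq\frac{|v'|^2}{Nr_*}.$$
On $Z$ we have $r_i\geq r_*/4$. So $|d\Phi|\leq C\sqrt N/r_*$ and $|\Hess\Phi|\leq CN/r_*^2$ in the operator norm, whence $|\Hess(\Phi\bar r)|\leq CN/r_*$. Also $\Hess(\Phi\bar r)(v',v')=0$, because $\Phi\bar r$ is linear in $\mathbf r$ and $\nabla_{\partial_{r_i}}\partial_{r_j}=0$. It follows that
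$$r_*\Hess U(v,v)\geq\frac{|v''|^2+\sigma|v'|^2}{N}-CN\alpha\left(|v''|^2+2|v'||v''|\right).$$
As $\sqrt\sigma=\alpha^{3/4}$, we have $2\alpha|v'||v''|\leq\alpha^{1/4}(|v''|^2+\sigma|v'|^2)$. The right side above is thus at least
$$\left(\frac1N-2CN\alpha^{1/4}\right)\left(|v''|^2+\sigma|v'|^2\right).$$
This is nonnegative for large $N$, since $\alpha$ decays exponentially.
\end{proof}

We combine $U$ with the $r_i$ by a multiplicative version of the standard regularized maximum (cf. [D, Chapter I]). Let $\xi_0,\dots,\xi_{N+1}$ be independent random variables of mean $1$, with a smooth density supported in $[1-\sigma,1+\sigma]$. For $z\in[0,\infty)^{N+2}$ put
$$\cM(z)=\mathbb E\max_j\xi_jz_j,\qquad\text{and let }\ \kappa=\frac{1-\sigma}{1+\sigma}.$$
The following facts are immediate. For the smoothness in (c), discard the zero coordinates by (b) and integrate in the variables $\xi_jz_j$.

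\vskip1mm
\noindent(a) $\cM$ is convex, nondecreasing in each variable and positively homogeneous of degree $1$, and $\cM(z)\geq\max_jz_j$.

\noindent(b) Near a point where $z_j<\kappa\max_kz_k$, $\cM$ does not depend on $z_j$.

\noindent(c) $\cM$ is smooth away from the origin, and $\sum_j\partial_j\cM\leq1+\sigma$.
\vskip1mm

\noindent The function we want is
$$u=\cM(1,r_1,\dots,r_N,U)\in C^\infty(P).$$

\begin{lemma}\label{u}
If $N$ is large, then the following hold.

\noindent{\rm(i)} Near a point where $r_i<\hat r/4$, the function $u$ does not depend on $x_i$.

\noindent{\rm(ii)} $u$ is homogeneous where $r_*>2$ and all $r_i>\frac1{10}$.

\noindent{\rm(iii)} $u$ is convex, and $|du|$ and $\hat r\,|\Hess u|$ are bounded on $P$.
\end{lemma}

\begin{proof}
If $r_i<\hat r/4$, then $\bar r\leq(1-\frac3{4N})\hat r$. Since $|\mathbf r|\leq N\bar r$, we get for large $N$
$$U\leq\Big(1+\frac1{3N}+N\sigma\Big)\Big(1-\frac3{4N}\Big)\hat r<\Big(1-\frac1{3N}\Big)\hat r<\kappa\hat r.$$
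By (b), neither $U$ nor $r_i$ affects $u$ near such a point. This proves (i). If $r_*>2$, then by (b) the argument $1$ does not affect $u$, and (ii) follows.

For (iii), let $z=(1,\mathbf r,U)$. Then
$$\Hess u=\sum_{j,k}\partial_j\partial_k\cM\;dz_j\otimes dz_k+\sum_j\partial_j\cM\;\Hess z_j.$$
We have just seen that the terms involving $U$ vanish outside $Z$. So $\Hess u\geq0$ by (a), Lemma \ref{Uconvex} and the convexity of the $r_i$. The terms involving $r_i$ vanish unless $r_i\geq\kappa\hat r$. Thus every $z_j$ which contributes has $|dz_j|=O(1)$ and $|\Hess z_j|=O(1/\hat r)$. By homogeneity, the second derivatives of $\cM$ are $O(1/\hat r)$. The two bounds follow.
\end{proof}

\subsection{The total curvature of the graph}

Let $Y=Y_1\times\dots\times Y_N$. On the product of the conical parts, $a$ is a function of $\theta\in Y$ alone. For each $\theta$ we have a convex function
$$u_\theta(\mathbf r)=\cM\big(1,\mathbf r,a(\theta)\bar r+\sigma|\mathbf r|\big)$$
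on the whole orthant $[0,\infty)^N$, and we put
$$J(\theta)=\int_{(0,\infty)^N}\det\Big(\frac{\partial^2u_\theta}{\partial r_i\partial r_j}\Big)\,d\mathbf r.$$

\begin{lemma}\label{leading}
For every $\epsilon>0$, the form $\Omega(g_{\epsilon u})$ is supported in the compact set $Z_0=Z\cap\{r_*\leq2\}$. As $\epsilon\to0$,
$$\int_P\Omega(g_{\epsilon u})=(2\pi)^{-n/2}(N-1)!!\;I\,\epsilon^N+O(\epsilon^{N+2}),\quad\text{where }\ I=\int_YJ\,d\mu_1\cdots d\mu_N.$$
\end{lemma}

\begin{proof}
Let $H=\Hess u$. Near a point outside $Z$, $u$ does not depend on some $x_i$. Then $[e^RH^{2j}]$ has the factor $[e^{R_i}]$, computed on $W_i$, which is zero because $d_i$ is odd. On $Z\setminus Z_0$ we have $[e^RH^{2j}]=0$ by (\ref{euler}) and Lemma \ref{u}(ii). So every term of (\ref{omega}) is supported in $Z_0$.

The form $e^R=\prod e^{R_i}$ has no component of degree larger than $\sum2l_i=n-N$. Its component of that degree is $\prod R_i^{l_i}/l_i!$. Hence $[e^RH^{2j}]=0$ for $2j<N$. Recall that $N$ is even. By (\ref{cone}), the form $\prod R_i^{l_i}$ fills all directions tangent to the links, in both slots. So only the radial block $H(\partial_{r_i},\partial_{r_j})=\partial_{r_i}\partial_{r_j}u$ enters the term with $2j=N$, and on $Z_0$
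$$[e^RH^N/N!]\,d\vol_g=\det\Big(\frac{\partial^2u_\theta}{\partial r_i\partial r_j}\Big)\,d\mathbf r\,d\mu_1\cdots d\mu_N.$$
If $\mathbf r$ violates the inequalities defining $Z_0$, then near $\mathbf r$ the function $u_\theta$ is independent of some $r_i$ or is homogeneous, by the proof of Lemma \ref{u}. The determinant vanishes in either case. Thus the integral of the last display over $Z_0$ is $I$. The expansion now follows from (\ref{omega}) applied to $\epsilon u$, because $w=1+O(\epsilon^2)$ and $N!=2^{N/2}(N/2)!\,(N-1)!!$.
\end{proof}

The weight $J$ is proportional to $a$, up to an error much smaller than $\alpha$.

\begin{lemma}\label{weight}
If $N$ is large, then $0\leq N!\,J(\theta)-a(\theta)\leq8N^2\sigma$ for all $\theta\in Y$.
\end{lemma}

\begin{proof}
Since $u_\theta$ is smooth and convex, $J(\theta)$ is the volume of the gradient image $\Gamma=\nabla u_\theta((0,\infty)^N)$. Let $e_1,\dots,e_N$ be the standard basis of $\R^N$, and put
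$$b=\frac aN(1,\dots,1),\qquad Q=\operatorname{conv}\{0,e_1,\dots,e_N,b\}.$$
The polytope $Q$ is the standard simplex together with a pyramid with apex $b$ over the facet $\{\sum v_i=1\}$. So $\vol Q=a/N!$. As $a(N-1)\leq N$, setting one coordinate equal to zero maps each vertex of $Q$ into $Q$. Hence $Q$ contains every nonnegative vector which is coordinatewise at most a point of $Q$.

{\bf Claim}: $\operatorname{int}Q\subset\Gamma\subset(1+\sigma)(1+N\sigma)Q$.

Let $v\in\operatorname{int}Q$. By (a), $u_\theta(\mathbf r)\geq\max\{r_*,a\bar r\}$, and the right side is the support function of $Q$ on the orthant. So $u_\theta-\langle v,\cdot\rangle$ tends to $+\infty$ and attains a minimum on $[0,\infty)^N$. Where $r_i=0$, its $r_i$-derivative is $-v_i<0$. The minimum is therefore interior, and $v\in\Gamma$.

For the second inclusion, note that
$$\nabla u_\theta=\sum_{i=1}^N\partial_i\cM\;e_i+\partial_{N+1}\cM\;\Big(b+\sigma\frac{\mathbf r}{|\mathbf r|}\Big).$$
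The vector in parentheses is nonnegative and coordinatewise at most $(1+N\sigma)b$, so it lies in $(1+N\sigma)Q$. The claim now follows from (a) and (c).

By the claim, $a\leq N!\,J\leq(1+\sigma)^N(1+N\sigma)^Na$. This gives the lemma, because $\sigma$ decays exponentially with $N$.
\end{proof}

\noindent{\it Proof of Theorem A.} Since $\mu_N$ is positive, Lemma \ref{weight} and (\ref{gap}) give
\begin{align*}
\frac{N!\,I}{\mu_N(Y_N)}&\leq\Big(1+\frac1{4N}\Big)|S|^{N-1}-\alpha B^{N-1}+8N^2\alpha^{3/2}T^{N-1}\\
&\leq\alpha B^{N-1}\Big((2+8N^2)\lambda^{N-1}-1\Big).
\end{align*}
Thus $I<0$ for large $N$. None of the lower bounds imposed on $N$ depends on $\delta$, so together they determine $n_0$.

Let $n\geq n_0$ be even and let $L>1$. By Lemma \ref{blocks}(i), for small $\delta$ we can identify $P$ with $\R^n$ so that $L^{-1/3}g_E\leq g\leq L^{1/3}g_E$. By Lemmas \ref{graph} and \ref{u}, the metric $g_{\epsilon u}$ has $\sec\geq0$, and $g\leq g_{\epsilon u}\leq L^{1/3}g$ for small $\epsilon$. By Lemma \ref{leading}, $\Omega(g_{\epsilon u})$ has compact support, and its integral is negative for small $\epsilon>0$. \hfill$\Box$

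\section{Proof of Theorem B}

We keep the $P$, $u$ and $\epsilon$ just chosen. From now on, constants may depend on all of them. Put
$$\psi=\sqrt{1+|\mathbf r|^2}.$$
This function is comparable to $\hat r$, and $|d\psi|$ is bounded. By the Cauchy--Schwarz inequality,
\begin{align*}
\Hess\psi&=\frac1\psi\sum_i\big(r_i\Hess r_i+dr_i\otimes dr_i\big)-\frac1{\psi^3}\Big(\sum_ir_idr_i\Big)^{\otimes2}\\
&\geq\frac1\psi\sum_ir_i\Hess r_i+\frac1{\psi^3}\sum_idr_i\otimes dr_i>0.
\end{align*}
We shall add a small multiple of $\psi$ to $\epsilon u$. Since this change is not compactly supported, we need an estimate at infinity.

\begin{lemma}\label{integrable}
For all integers $s,s'\geq0$, the function $[e^R(\Hess u)^s(\Hess\psi)^{s'}]$ is integrable on $P$.
\end{lemma}

\begin{proof}
It suffices to treat
$$F=[R_1^{k_1}\cdots R_N^{k_N}(\Hess u)^s(\Hess\psi)^{s'}],$$
where $0\leq k_i\leq l_i$ and $s+s'=\sum(d_i-2k_i)$. We have $|R_i|\leq Cr_i^{-2}$. By Lemma \ref{u}(iii) and the formula for $\Hess\psi$, we also have $|\Hess u|+|\Hess\psi|\leq C/\psi$. So on the shell $D_\rho=\{\rho\leq\psi\leq2\rho\}$,
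$$|F|\leq C\prod_i\omega_i,\qquad\text{where }\ \omega_i=r_i^{-2k_i}\rho^{2k_i-d_i}.$$
Since $d_i-2k_i\geq1$, integration over $W_i$ gives, for $\rho\geq1$,
$$\int_{\{r_i\leq2\rho\}}\omega_i\leq C,\qquad\int_{\{r_i\leq1/10\}}\omega_i\leq\frac C\rho.$$
Thus the part of $D_\rho$ where some $r_i\leq\frac1{10}$ contributes at most $C/\rho$ to $\int|F|$.

On the remaining part of $D_\rho$, for large $\rho$, both $u$ and $|\mathbf r|$ are homogeneous, and $\Hess\psi=\Hess|\mathbf r|+O(\rho^{-3})$. By (\ref{euler}), $F$ becomes zero when $\psi$ is replaced by $|\mathbf r|$. Hence $|F|\leq C\rho^{-2}\prod\omega_i$ on this part.

Altogether $\int_{D_\rho}|F|\leq C/\rho$ for large $\rho$. Summing over dyadic values of $\rho$ proves the lemma.
\end{proof}

\noindent{\it Proof of Theorem B.} For $t\in[0,1]$ let $g^t=g_{\epsilon u+t\psi}$. If $t>0$, then $g^t$ has $\sec>0$ by Lemma \ref{graph}. By (\ref{omega}), Lemma \ref{integrable} and the inequality $w\geq1$, the densities of the forms $\Omega(g^t)$ are bounded by a single integrable function. They depend continuously on $t$, so $\int_P\Omega(g^t)$ is continuous in $t$ by dominated convergence. It is negative at $t=0$, and hence for small $t>0$. Finally, as $|du|$ and $|d\psi|$ are bounded, $L^{-1}g_E\leq g^t\leq Lg_E$ for small $t$. \hfill$\Box$

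\section*{Appendix}

\noindent{\bf Proof of Theorem \ref{geroch}:}

Let $e^1,e^2,e^3,f^1,f^2,f^3$ be an orthonormal coframe of $\R^3\oplus\R^3$, and let $g_1,g_2$ be the metrics of the two summands. Put
$$X=\sum e^i\otimes f^i,\qquad X'=\sum f^i\otimes e^i,\qquad\omega=\sum e^i\wedge f^i,\qquad K=\omega\otimes\omega,$$
$$A=X^2+X'^2+XX'+K,\qquad R=\frac{g_1^2}2+\frac{g_2^2}2+\frac A3.$$
We have $A=\frac34(X+X')^2+\frac12\big(\frac12(X-X')^2+2K\big)$. The first summand is a multiple of the square of a symmetric form. The second is a multiple of the $\omega$-dependent part of the Fubini--Study curvature tensor. So $R$ is an algebraic curvature tensor.

The double form $K-\frac12(X-X')^2$ is the $4$-form $\omega\wedge\omega/2$, and it vanishes on $(x,y;x,y)$. Subtracting one third of it from $R$, we find
$$R(x,y;x,y)=\sum_{i<j}\big((e^i\wedge e^j+f^i\wedge f^j)(x,y)\big)^2\geq0.$$

A term of top degree contains exactly six $e$'s, three in each slot. So only $A^3$ and $g_1^2g_2^2A$ contribute to $[R^3]$. The latter contributes nothing, because $A$ vanishes on $(x,y;x,y)$ when $x$ and $y$ lie in different summands. In $A^3$, only monomials with equal powers of $X$ and $X'$ contribute, and
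$$[X^3X'^3]=-36,\quad[X^2X'^2K]=12,\quad[XX'K^2]=-12,\quad[K^3]=36.$$
Therefore
$$27[R^3]=[A^3]=7(-36)+9\cdot12+3(-12)+36=-144<0.$$
Adding a small positive multiple of $(g_1+g_2)^2$ to $R$ makes all sectional curvatures positive and keeps this sign. \hfill$\Box$

\vskip3mm
\noindent{\bf Proof of Lemma \ref{blocks}:}

We first insert Geroch's tensor into the unit sphere $(S^6,h_0)$ by a logarithmic cutoff. This device is familiar from Gromov's local flexibility principle (see [BH]).

Fix $o\in S^6$. By Theorem \ref{geroch} and scaling, there is a curvature tensor $G$ on $T_oS^6$ with $\sec_G\geq1$ and $[G^3]<0$. Put $D=G-h_0^2/2$, so that $\sec_D\geq0$. Given a small $\eta>0$, choose a smooth $\zeta:\R\to[0,1]$ which equals $1$ near $-\infty$, vanishes on $[\log\eta,\infty)$, and has $|\zeta'|,|\zeta''|\leq\eta$. In normal coordinates $y$ at $o$, define
$$k=\zeta(\log|y|)\,q,\qquad\text{where }\ q_y(v,v')=-\tfrac13D(v,y;v',y),$$
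and extend $k$ by zero to $S^6$. Then $\|k\|_{C^1}=O(\eta)$ and $\partial^2k=\zeta\,\partial^2q+O(\eta)$. Define $\dot R$ by
$$R_{h_0+tk}-\tfrac12(h_0+tk)^2=t\dot R+O(t^2).$$
The linearized curvature of $q$ at the Euclidean metric is $D$. Hence $\dot R=D$ at $o$, $\dot R=\zeta D+O(\eta)$ for $|y|\leq\eta$, and $\dot R=0$ elsewhere. So if $\eta$ is small, and $\delta$ is then chosen small,
\begin{equation}\tag{A.1}
\sec_{h_0+tk}\geq1-\frac\delta{10}\qquad\text{for }0\leq t\leq\delta.
\end{equation}

Next we fill in the cone. Fix smooth nondecreasing functions $F,\chi:[0,\infty)\to[0,1]$, independent of $\eta$ and $\delta$, as follows. The function $F$ vanishes near $0$, equals $1$ on $[3,\infty)$, and has $F\geq\frac12$ and $F'>0$ on $[1,2]$. The function $\chi$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. In polar coordinates on $\R^7$, put
$$f(s)=\int_0^s\sqrt{1-\delta F},\qquad g=ds^2+f(s)^2\big(h_0+\delta\chi(s)k\big).$$
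This metric is flat near the origin. Its bi-Lipschitz constant relative to $g_E$ tends to $1$ as $\delta\to0$.

To check that $\sec_g\geq0$, recall that a warped product $ds^2+f^2h$ satisfies
$$\sec\geq\min\Big\{-\frac{f''}f,\ \frac{\min\sec_h-f'^2}{f^2}\Big\}.$$
Together with (A.1), this gives $\sec_g\geq0$ for $s\notin[1,2]$. For $s_0\in[1,2]$, compare $g$ with the warped product in which $\chi$ is replaced by the constant $\chi(s_0)$. At $s=s_0$ the latter has $\sec\geq c_0\delta$, with $c_0>0$ independent of $\eta$ and $\delta$. The two metrics agree at $s=s_0$, and their first and second derivatives there differ by $O(\delta\|k\|_{C^1})=O(\delta\eta)$. Hence their curvature tensors differ by $O(\delta\eta)$. We fix $\eta$ so small that $\sec_g\geq0$ also holds for $s\in[1,2]$, for all small $\delta$.

For $s\geq3$ we have $f=\sqrt{1-\delta}\,(s+s_1)$ with $s_1>0$. So $g$ is conical there, with link metric
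$$h_\delta=(1-\delta)(h_0+\delta k).$$
Let $r=r(s)$ be smooth, with $r'$ nondecreasing, $r'(s)=s$ near $0$, and $r=s+s_1$ for $s\geq3$. Then $r\geq s_1$ and $\Hess r=r''ds^2+r'\Hess s$. For small $\delta$, the form
$$\Hess s=ff'(h_0+\delta\chi k)+\tfrac12\delta f^2\chi'k$$
is positive definite on the spheres $\{s=\text{const}\}$. So $r$ satisfies condition (i) in the definition of a block. We now multiply both $r$ and all lengths by a small constant, so that the conical part contains $\{r\geq\frac1{10}\}$. This leaves the link unchanged. After a dilation of $\R^7$, it also leaves the bi-Lipschitz constant unchanged. The result is $W_\delta$.

By the definition of $\dot R$,
$$R_{h_\delta}-\tfrac12h_\delta^2=\delta\big(\dot R+\tfrac12h_0^2\big)+O(\delta^2).$$
Hence $\delta^{-3}\mu_\delta$ converges to $\mu_0=\frac16[(\dot R+\frac12h_0^2)^3]\,d\vol_{h_0}$. The density of $\mu_0$ is $\frac16[G^3]<0$ at $o$, and it is $15$ outside the support of $k$. This proves (ii).

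Finally, the same construction with $k=0$ works on $\R^d$ and gives $W^d_\delta$. Its link has constant curvature $(1-\delta)^{-1}>1$, which proves (iii). \hfill$\Box$

\end{document}
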